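# Khintchine's theorem on toric varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the theorems of Khintchine and Jarník for split toric varieties whose tangent bundle satisfies a stability condition, over any number field and at any place. For the anticanonical height on a toric surface, Khintchine's theorem holds exactly for the iterated blow-ups of the plane.

**Résumé.** Nous démontrons les théorèmes de Khintchine et de Jarník pour les variétés toriques déployées dont le fibré tangent vérifie une condition de stabilité.

**Contents.** 1. Introduction. 2. Toolbox. 3. Rational approximations. References.

## 1. Introduction

The subject of this paper is the approximation of almost every point of a toric variety by rational points of that variety, in terms of their height.

For projective space the answer is due to Khintchine [14]: the set of points approximable at a given rate is null or full according as the sum of the volumes of the corresponding balls converges or diverges. Lang [16, p. 189] asked for such theorems on homogeneous varieties. Zero-one laws have been obtained by homogeneous dynamics for spheres [15], quadrics [6] and flag varieties [21]. Ghosh, Gorodnik and Nevo [7] treated homogeneous varieties of simple groups by spectral methods, with a loss in the exponent. These methods require a semisimple group, and among split projective toric varieties they reach only products of projective spaces.

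On a general toric variety, the rational points of bounded height were counted by Batyrev and Tschinkel [1, 2], and they are equidistributed [4, 13]. Best approximations to a fixed rational point are studied in [12, 18]. Peyre [20] has related the distribution of rational points to the slopes of the tangent bundle. Khintchine's theorem requires control of the points at the scale of their mean spacing, without the loss of any logarithm. To our knowledge, this has not been available.

Let $X$ be a smooth projective compactification of a split torus $T$ of dimension $n\ge2$ over a number field $F$, equivariant under $T$. Let $H$ be a height attached to a big line bundle $L$. Let $v$ be any place of $F$ and $|\cdot|$ its normalized absolute value. We fix a function $\operatorname{dist}$ on $X(F_v)^2$ comparable in charts to $\max|x_i-y_i|$. It is a distance, or the square of one if $v$ is complex. For a positive non-increasing function $\psi$, put
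$$\mathscr W(\psi)=\{y\in X(F_v)\,;\ \operatorname{dist}(y,r)\le\psi(H(r))\text{ for infinitely many }r\in T(F)\}.$$

Let $D_\alpha$ be the boundary divisors and $e_\alpha$ the primitive generators of the corresponding rays. Let $a$ be the least real number such that $K_X+aL$ is effective. We call $(X,L)$ *stable* if some movable curve class $C$ with $(K_X+aL)\cdot C=0$ satisfies
$$\frac1{\dim W}\sum_{e_\alpha\in W}D_\alpha\cdot C<\frac1n\,(-K_X\cdot C)$$
for every subspace $W$ with $0<\dim W<n$. These inequalities express the slope stability of the tangent bundle with respect to $C$.

For stable pairs, Theorem 3.6.1 asserts that **$\mathscr W(\psi)$ has measure zero or full measure according as**
$$\sum_{r\in T(F)}\psi(H(r))^n$$
**converges or diverges.** Jarník's theorem on Hausdorff measures follows (Corollary 3.6.2).

When $L=-K_X$, the hypothesis holds for all toric blow-ups of $\mathbf P^n$, and whenever the tangent bundle is stable for some polarization. For example, the del Pezzo surface of degree six gives the following statement. For almost every $y\in\mathbf R^2$, the inequality
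$$\max_i\Big|y_i-\frac{p_i}q\Big|\le\psi\Big(\frac{q^3}{\gcd(p_1,p_2)\gcd(p_1,q)\gcd(p_2,q)}\Big)$$
has infinitely many primitive solutions if and only if $\int^\infty\psi(t)^2(\log t)^3\,dt=\infty$.

For the anticanonical height, stability is also necessary, under a mild condition on $K_X$ which every surface satisfies (Theorem 3.7.1). Thus Khintchine's theorem holds on a toric surface if and only if it is an iterated blow-up of $\mathbf P^2$.

Section 2 contains preliminaries on algebraic numbers, exponential sums and fans, and Section 3 contains the proofs. As in [2], we take the Fourier transform on the torus, which factors into one-variable sums indexed by the boundary divisors. As in [4], the characters may be ramified at $v$. At the scale we need, square-root cancellation in each factor is not sufficient, and we use three further devices:

- We keep only the points whose Cox coordinates split into factors of nearly equal size, in the spirit of [17]. They form a positive proportion of all points.
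- We show that the factors are rarely large simultaneously. This rests on an idea of Heath-Brown [10], also exploited in [9]: large values of a Dirichlet polynomial have little additive structure.
- We obtain cancellation between the factors from the generalized von Neumann inequality of Gowers and Green–Tao [8]. A matroid argument supplies a class $C$ for which this is possible.

## 2. Toolbox

### 2.1. Algebraic numbers

Put $\mathfrak m=p^2\mathfrak o_F$ if $v$ lies above a prime $p$, and $\mathfrak m=\mathfrak o_F$ otherwise. Fix concentric open balls $\mathscr U\Subset\mathscr U'$ about $1$ in $F\otimes\mathbf R$. We take them so small that on $\mathscr U'$ every coordinate is within $1/2$ of $1$, the norm lies strictly between $2^{-1/2}$ and $2^{1/2}$, and no ratio of two distinct elements is a unit. Put
$$\mathscr I_j=(1+\mathfrak m)\cap 2^{j/[F:\mathbf Q]}\mathscr U,$$
and let $\mathscr P_j$ be the set of elements of $\mathscr I_j$ which generate a prime ideal. Distinct elements of $\bigcup\mathscr I_j$ generate distinct ideals.

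For large $j$ we have $\#\mathscr I_j\asymp2^j$. The prime number theorem for prime elements in a region and a residue class [19] gives $\#\mathscr P_j\asymp2^j/j$.

In a product of a fixed number of sets $\mathscr I_j$ with large indices, the pairwise coprime tuples form a proportion $\gg1$. Indeed, the primes of bounded norm impose congruence conditions. The remaining primes remove few tuples, since a prime $\mathfrak p$ divides a proportion $O(1/\mathrm N\mathfrak p)$ of $\mathscr I_j$.

For $s\in\mathscr I_j$, let $\log s\in F_v$ be the principal value or the $p$-adic logarithm.

**Lemma 2.1.1.** *Let $\lambda=\sum\log s_i-\sum\log s'_i$ involve a bounded number of elements of $\bigcup\mathscr I_j$. Assume that $x=\prod s_i$ and $x'=\prod s_i'$ have norm at most $B$. If $\lambda\ne0$, then $|\lambda|\gg1/B$.*

*Proof.* All conjugates of $x$ and $x'$ are $O(B^{1/[F:\mathbf Q]})$. If $x\neq x'$, the product formula for $x-x'$ gives $|e^\lambda-1|=|x/x'-1|\gg1/B$. If $x=x'$, then $v$ is complex and $\lambda\in2\pi i\mathbf Z$. ∎

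### 2.2. Exponential sums

Fix a non-trivial additive character $\chi$ of $F_v$. For a finite sum $\Delta(u)=\sum_\lambda c_\lambda\chi(\lambda u)$ and $Q\ge1$, put
$$\|\Delta\|_Q=\sup_{\xi\in F_v}\ \sum_{|\lambda-\xi|\le1/Q}|c_\lambda| .$$

Let $f$ be supported in a ball $|u|\ll Q$. Then $\hat f$ equals its convolution with a rapidly decreasing kernel of scale $1/Q$. Cover $F_v$ by balls of radius $1/Q$ with bounded overlap. By Plancherel's formula, the suprema of $|\hat f|^2$ on these balls have sum $O(Q\|f\|_2^2)$. For two such functions, fixed $c_1,c_2\in\mathbf Q^\times$ and any $z\in F_v$, the Cauchy–Schwarz inequality now gives
$$\iint\Delta(c_1u_1+c_2u_2+z)f_1(u_1)f_2(u_2)\,du_1du_2\ll Q\|\Delta\|_Q\|f_1\|_2\|f_2\|_2.\tag{2.2.1}$$
Majorizing a ball by a function with compactly supported Fourier transform, we also get
$$\int_{|u|\ll Q}|\Delta(u)|^2du\ll Q\|\Delta\|_Q\sum|c_\lambda|.\tag{2.2.2}$$

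Fix a smooth function $\omega\ge0$, compactly supported in $\mathscr U'$ and equal to $1$ on $\mathscr U$. With $Y=2^{j/[F:\mathbf Q]}$, let $A_j(u)$ be the mean of $\chi(u\log s)$ over $s\in1+\mathfrak m$, weighted by $\omega(s/Y)$.

**Lemma 2.2.3.** *For every $C$ there is $\varepsilon>0$ such that $A_j(u)\ll(1+|u|)^{-n-1}+Y^{-\varepsilon}$ for $|u|\le Y^C$.*

*Proof.* Suppose first that $|u|\le Y^{1/8}$. If $v$ is archimedean, we replace the sum by an integral, with error $O(Y^{-1/2})$. Up to a factor of modulus one, the integral is the Fourier transform of a fixed smooth function with compact support. If $v$ is finite, the summand is periodic modulo an ideal of norm $O(Y^{1/8})$. With the same error, $A_j(u)$ is then the mean of $\chi(ux)$ over $x\in p^2\mathfrak o_v$, which vanishes for large $|u|$.

For $|u|>Y^{1/8}$ we use Weyl differencing. Write $|u|=Y^{1/100}\rho^{-r}$, where $r\ge3$ is a bounded integer and $Y^{-1/20}\le\rho\le Y^{-1/40}$. Define a set $\mathscr H\subset\mathfrak m$ as follows.

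- If $v$ is archimedean, $\mathscr H$ consists of the $h$ whose conjugates have modulus at most $\rho'Y$, where $\rho'>0$ and $|\rho'|=\rho$.
- If $v$ is finite, $\mathscr H$ consists of the $h$ with $|h|\le\rho$ whose conjugates have modulus at most $Y^{1/2}$.

In both cases $|h/s|\ll\rho$, and translation by $h$ changes the distribution of $s$ by $O(Y^{-\varepsilon})$ in total variation. By lattice point counting, the image of $\mathscr H$ in $F_v$ is equidistributed in a ball of radius $\asymp\rho|s|$, with error $O(Y^{-\varepsilon})$, at all relative scales $\gg Y^{-1/100}$.

Replace $s$ by $s+h_1+\dots+h_r$, average over $h_i\in\mathscr H$, and apply the Cauchy–Schwarz inequality once for each $h_i$. Since $|u|\rho^{r+1}\le Y^{-1/100}$, Taylor's formula for the logarithm gives
$$|A_j(u)|^{2^r}\ll\Big|\mathbf E_{s,h,h'}\,\chi\Big(\pm(r-1)!\,u\prod_{i=1}^r\frac{h_i-h_i'}s\Big)\Big|+Y^{-\varepsilon}.$$
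The phase has the form $\xi(h_1-h_1')/s$, with $\xi$ independent of $h_1$. Outside an event of probability $O(Y^{-\varepsilon})$, we have $Y^{1/200}\ll|\xi|\rho\ll Y^{1/100}$. For such $\xi$, the mean over $h_1$ is $O(Y^{-\varepsilon})$, by equidistribution and the decay of the Fourier transform of a ball. ∎

### 2.3. Toric varieties and heights

Let $M$ and $N$ be the lattices of characters and cocharacters of $T$, and let $\mathscr A$ index the rays. We identify a curve class $C$ with the family $\theta_\alpha=D_\alpha\cdot C$. Movable classes are then the families $\theta\in\mathbf R_{\geq0}^{\mathscr A}$ with $\sum\theta_\alpha e_\alpha=0$. Let $\mathscr C_L$ be the cone of movable classes orthogonal to $K_X+aL$, and put $b=\dim\mathscr C_L$. The theorem of Batyrev and Tschinkel [1] implies
$$\#\{r\in T(F)\,;\ H(r)\le B\}\asymp B^a(\log B)^{b-1}.\tag{2.3.1}$$

Let $\mathscr A_L$ be the union of the supports of the elements of $\mathscr C_L$. Write $K_X+aL\sim\sum c_\alpha D_\alpha$ with $c_\alpha\ge0$. Then $c_\alpha=0$ on $\mathscr A_L$, so $\mathscr C_L$ consists of all movable classes supported on $\mathscr A_L$. Let $\varphi$ be the function on $N_{\mathbf R}$ which is linear on the cones of the fan and satisfies $\varphi(e_\alpha)=1+c_\alpha$. The standard description of toric heights [1, 2] reads
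$$H(r)^a\asymp\prod_{\mathfrak p}\mathrm N\mathfrak p^{\,\varphi(\operatorname{ord}_{\mathfrak p}r)}\prod_{w\mid\infty}e^{\varphi(-\log|r|_w)}.\tag{2.3.2}$$

### 2.4. Stable classes

**Definition 2.4.1.** *A class $\theta\in\mathscr C_L$ is stable if $\sum_{e_\alpha\in W}\theta_\alpha<\frac{\dim W}n\sum_\alpha\theta_\alpha$ for every non-zero proper subspace $W\subset N_{\mathbf R}$. The pair $(X,L)$ is stable if such a class exists.*

When $\theta$ is the $(n-1)$-st power of an ample class, this is the criterion for slope stability of the tangent bundle [11, Proposition 1.2]. If the fan contains the $n+1$ rays of $\mathbf P^n$, their indicator function is a stable class for $L=-K_X$.

Assume that $(X,L)$ is stable, and put $m=\#\mathscr A_L$. The vectors indexed by $\mathscr A_L$ span $N_{\mathbf R}$, so $b=m-n$. Let $\Lambda$ be the set of lines which they generate. Each $\ell\in\Lambda$ contains one of these vectors or two opposite ones. We choose one, $e_\ell$, and put $\theta_\ell=\sum_{e_\alpha\in\ell}\theta_\alpha$. For a set $S$ of rays or lines, $\theta(S)$ denotes its total weight and $\operatorname{rk}S$ the dimension of its span.

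Following [8], we say that $\ell\in S$ has *complexity at most $s$ in $S$* if $S\setminus\{\ell\}$ is a union of $s+1$ sets whose spans do not contain $\ell$. This always holds with $s=\#\Lambda$.

**Lemma 2.4.2.** *There exist $\kappa\in(0,1)$ and a class $\theta\in\mathscr C_L$, rational and positive on $\mathscr A_L$, with $\theta(\Lambda)=n$, such that:*

*a) $\theta(S)\le\operatorname{rk}S-\kappa$ for every non-empty proper subset $S\subset\Lambda$;*

*b) every non-empty $S\subset\Lambda$ contains a line $\ell$ which, for some $s\geq1$, has complexity at most $s$ in $S$ and satisfies $\theta_\ell\le2^{1-s}-\kappa$.*

*Proof.* Consider the polytope of classes $\theta\in\mathscr C_L$ of total weight $n$ with $\theta(S)\le\operatorname{rk}S$ for all $S\subset\mathscr A_L$. It contains a stable class $\theta^+$ which is positive on $\mathscr A_L$. Let $\theta^0$ be a vertex, with support $\mathscr A_0$. We claim that
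$$\#S\le2\operatorname{rk}S\qquad\text{for all }S\subset\mathscr A_0.$$

Call $U\subset\mathscr A_L$ tight if $\theta^0(U)=\operatorname{rk}U$. The rank is submodular, so unions and intersections of tight sets are tight. Take a maximal chain of tight sets $U_i$ from $\varnothing$ to $\mathscr A_L$. By maximality, every tight set is a union of blocks $U_i\setminus U_{i-1}$. An element of $\mathscr A_0$ in the $i$-th block lies outside the span of $U_{i-1}$, because $U_{i-1}$ is tight. Hence $S$ meets at most $\operatorname{rk}S$ blocks.

If $\#S>2\operatorname{rk}S$, there is therefore a non-zero relation $\sum_{\alpha\in S}\epsilon_\alpha e_\alpha=0$ whose coefficients sum to zero on each block. Then $\theta^0\pm t\epsilon$ lies in the polytope for small $t$. This is impossible at a vertex, and the claim follows.

The half-open segment $(\theta^0,\theta^+]$ consists of positive stable classes. Such classes form an open subset of the rational affine space defined in $\mathbf R^{\mathscr A_L}$ by $\sum\theta_\alpha e_\alpha=0$ and $\sum\theta_\alpha=n$. Choose a rational one, $\theta$, close to $\theta^0$. If $\#\Lambda=2n$, we also require that the $\theta_\ell$ are not all equal to $1/2$. This excludes a proper affine subspace, since $2n>n+1$.

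It suffices to prove a) and b) with strict inequalities and $\kappa=0$. Property a) follows from stability if $\operatorname{rk}S<n$, and from positivity otherwise. In particular $\theta_\ell<1$ for all $\ell$.

We turn to b). If $\theta^0_\ell=0$ for some $\ell\in S$, then $\theta_\ell$ is as small as we wish, and we take $s=\#\Lambda$. Otherwise, we use the Rado–Edmonds theorem [5]: a family of vectors is a union of two independent families if every subfamily has cardinality at most twice its rank. Thus $S=S_1\sqcup S_2$ with $S_1$ and $S_2$ independent. We may assume that $S_1$ spans the same space as $S$.

If $S_2$ spans a smaller space, some $\ell\in S_1$ lies outside it, and we take $s=1$. If not, then $\#S=2\operatorname{rk}S$, and some $\ell\in S$ has $\theta_\ell<1/2$, by a) and our choice of $\theta$. By symmetry, suppose $\ell\in S_1$. Choose $\ell'\in S_2$ which occurs in the expansion of $e_\ell$ in the basis $S_2$. The sets $S_1\setminus\{\ell\}$, $S_2\setminus\{\ell'\}$ and $\{\ell'\}$ show that we may take $s=2$. ∎

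## 3. Rational approximations

### 3.1. Setup

Until Section 3.7 the pair $(X,L)$ is stable, and $\theta,\kappa$ are as in Lemma 2.4.2. Fix a basis of $N$ and put
$$C_0=m\max\|e_\alpha\|_\infty,\qquad\beta_0=\min\big(\kappa,\tfrac1{4C_0}\big),\qquad\beta_j=\beta_0(8m)^{-j},\qquad\gamma=\beta_m/n.$$
Choose an even integer $k$ such that $k\theta_\alpha$ is an integer $\ge2$ for each $\alpha\in\mathscr A_L$, and
$$m/k\le\gamma\kappa/(2n+4).\tag{3.1.1}$$
Finally, let $\eta>0$ be small in terms of all these data.

To each $\alpha\in\mathscr A_L$ we attach $k\theta_\alpha-1$ *slots*, and we number all the slots $i=1,\dots,nk-m$. Let $J$ be large, and let $h$ be a multiple of $nk$ with $J\le h/nk<(1+\eta)J$. Consider integers $(d_\alpha)_{\alpha\in\mathscr A_L}$ and $(j_i)$ such that
$$\sum d_\alpha e_\alpha=0,\qquad\sum d_\alpha=h,\qquad-\eta J\le d_\alpha-h\theta_\alpha/n\le\eta J,$$
$$(k+2i)\eta\le j_i/J-1\le(k+2i+1)\eta.$$
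Put $j_\alpha=d_\alpha-\sum j_i$, the sum being over the slots of $\alpha$. Then $j_\alpha=(1+O(\eta))J$ and $j_\alpha\le(1-\eta)J$.

The corresponding *box* is the set of tuples
$$x=((s_\alpha),(p_i))\in\prod\mathscr I_{j_\alpha}\times\prod\mathscr P_{j_i}$$
in which the $s_\alpha$ are pairwise coprime. Let $\mathscr F_h$ be the disjoint union of these boxes. Each box has $\asymp2^hh^{m-nk}$ elements. There are $\asymp h^{nk-m}$ choices of $(j_i)$ and $\asymp h^{b-1}$ choices of $d$. Hence
$$\#\mathscr F_h\asymp2^hh^{b-1}.\tag{3.1.2}$$

Put $x_\alpha=s_\alpha\prod p_i$, the product being over the slots of $\alpha$. Define
$$r(x)=\prod_\alpha e_\alpha(x_\alpha)\in T(F),\qquad z(x)=\sum_\alpha e_\alpha\otimes\Big(\log s_\alpha+\sum\log p_i\Big)\in N\otimes F_v,$$
so that $\exp z(x)=r(x)$. Since $\sum d_\alpha e_\alpha=0$, the vectors $z(x)$ and $\log|r(x)|_w$, for $w\mid\infty$, are bounded. The $x_\alpha$ are pairwise coprime, so (2.3.2) gives $H(r(x))^a\asymp2^h$.

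For fixed $J$, the map $x\mapsto r(x)$ is injective. Indeed, $r(x)$ determines the ideals $(x_\alpha)$, and the primes $p_i$ are recognized by their norms.

The main estimate is the following.

**Proposition 3.1.3.** *Let $x,x'$ be chosen independently and uniformly in two boxes with the same parameter $J$. There is a constant $C_1$ such that:*

*a) if $1\le Q\le2^{J/C_1}$, then $\mathbf P(|z(x)-z_0|\le1/Q)\ll Q^{-n}$, uniformly in $z_0$;*

*b) if $2^{(1-\eta)kJ}\le Q\le2^{(1+2\eta)kJ}$, then $\mathbf P(x\ne x',\ |z(x)-z(x')|\le1/Q)\ll Q^{-n}$.*

### 3.2. Fourier transforms

By dilating a fixed Schwartz–Bruhat function, we obtain a function $\Phi$ on $M\otimes F_v$ such that
$$\mathbf 1_{|z|\le1/Q}\le Q^{-n}\int\Phi(t)\chi(\langle t,z\rangle)\,dt.$$
It is supported in $|t|\ll Q$ and is a superposition of characters of total mass $O(1)$.

When bounding a probability from above, we may drop the coprimality of the $s_\alpha$ and give them the smooth weights of Section 2.2. This costs a constant factor. Since $\max_\alpha|\langle t,e_\alpha\rangle|\gg|t|$, Lemma 2.2.3 gives
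$$\prod_\alpha A_{j_\alpha}(\langle t,e_\alpha\rangle)\ll(1+|t|)^{-n-1}+2^{-\varepsilon J}\qquad(|t|\le2^{2kJ}),\tag{3.2.1}$$
with $\varepsilon>0$ *independent of $\eta$*. The probability in a) is therefore $\ll Q^{-n}(1+Q^n2^{-\varepsilon J})$, which proves a).

We now consider b). Put $R=Q^{1/k}$. We write $U\lesssim V$ for $U\ll Q^{C\eta}V$, where $C$ is independent of $\eta$. The sets $\mathscr I_j$ and $\mathscr P_j$ defining the two boxes have cardinality $RQ^{O(\eta)}$, and their elements have norm $RQ^{O(\eta)}$.

Let $P_i(u)$ and $P_i'(u)$ be the means of $\chi(u\log p_i)$ and $\chi(u\log p_i')$. Write
$$P_i\overline{P_i'}=\pi_i+E_i,$$
where $\pi_i=\mathbf P(p_i=p_i')\lesssim1/R$, and $E_i$ collects the terms with $p_i\ne p_i'$. Put $u_\ell=\langle t,e_\ell\rangle$. For a set $I$ of slots, define
$$G_\ell(u)=\prod_{i\in I}E_i(\pm u)\prod_{i\notin I}\pi_i,\qquad G(t)=\prod_{\ell\in\Lambda}G_\ell(u_\ell).$$
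The products defining $G_\ell$ run over the slots of the rays $\pm e_\ell$, with the corresponding signs. Note that $|G|\le1$.

Let $A(t)$ be the product in (3.2.1), multiplied by the conjugate of its analogue for the second box. The probability that $|z(x)-z(x')|\le1/Q$ and that $p_i\ne p_i'$ exactly for $i\in I$ is
$$\ll Q^{-n}\int\Phi(t)A(t)G(t)\,dt.\tag{3.2.2}$$

Let $\theta'_\ell$ be the number of slots on $\ell$, divided by $k$. Thus $\theta'_\ell\le\theta_\ell$ and $\sum\theta_\ell'=n-m/k$. Define
$$V_\ell(u)=\min\Big(Q,\ \min_P|P(u)|^{-2k}\Big)\in[1,Q],$$
where $P$ runs over the $P_i$ and $P_i'$ on $\ell$. Then
$$G_\ell(u)\lesssim V_\ell(u)^{-\theta_\ell'}.\tag{3.2.3}$$
By Lemma 2.1.1 we have $\|P^k\|_Q\lesssim1/Q$. Hence (2.2.2) gives
$$\int_{|u|\ll Q}|P(u)|^{2k}du\lesssim1.\tag{3.2.4}$$

### 3.3. Characters with large Fourier transform

**Lemma 3.3.1.** *Let $\Omega$ be the set of $t$ with $|t|\ll Q$ and $\min_\ell V_\ell(u_\ell)\le Q^{1-\gamma}$. Then $\int_\Omega|G(t)|\,dt\lesssim1$.*

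*Proof.* By (3.2.4), the set $Z_\ell(y)=\{|u|\ll Q\,;\ V_\ell(u)<2y\}$ has measure $\lesssim y$ for $1\le y\le Q$. Divide $\Omega$ into $O((\log Q)^m)$ pieces $\Omega(y)$ on which $y_\ell\le V_\ell(u_\ell)<2y_\ell$ for all $\ell$. Put
$$y_-=\min y_\ell\le Q^{1-\gamma},\qquad y_+=\max y_\ell,\qquad\varrho=y_+/y_-,\qquad\mu=\operatorname{vol}\Omega(y)\prod y_\ell^{-\theta_\ell}.$$
By (3.2.3), the contribution of $\Omega(y)$ is $\lesssim y_+^{m/k}\mu$. We bound $\mu$ in two ways.

*First bound.* Choose a basis $\Sigma\subset\Lambda$ greedily, in order of increasing $y_\ell$. The $u_\ell$, for $\ell\in\Sigma$, are coordinates, so $\operatorname{vol}\Omega(y)\lesssim\prod_{\ell\in\Sigma}y_\ell$. Put $S_\tau=\{\ell\,;\ y_\ell\le\tau\}$. Since $\#(\Sigma\cap S_\tau)=\operatorname{rk}S_\tau$, Lemma 2.4.2 a) gives
$$\mu\lesssim\exp\int_{y_-}^{y_+}\big(\theta(S_\tau)-\operatorname{rk}S_\tau\big)\frac{d\tau}\tau\le\varrho^{-\kappa}.\tag{3.3.2}$$

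*Second bound.* We claim that
$$\operatorname{vol}\Omega(y)\lesssim y_+^n\big((y_+/Q)^{1/2}+y_+^{-1/2}\big).\tag{3.3.3}$$
We may assume that $2y_+\le Q$. As all $\theta_\ell<1$, there is a line $\ell_3\notin\Sigma$. Its expansion in the basis involves at least two lines $\ell_1,\ell_2$. Fix the other $n-2$ coordinates; they range over a set of measure $\lesssim y_+^{n-2}$. Then $u_{\ell_3}=c_1u_{\ell_1}+c_2u_{\ell_2}+z$ with $c_1c_2\ne0$. On $\Omega(y)$, one of the sums $P$ on $\ell_3$ satisfies $|P(u_{\ell_3})|^k\gg y_+^{-1/2}$.

Let $\mathscr P$ be the set of primes defining $P$. Expand $|P|^k=P^{k/2}\overline P^{k/2}$, and let $\Pi$ be the sum of the terms in which all $k$ primes are distinct. This is a real function. Remove the distinctness condition by inclusion–exclusion over partitions, bounding trivially the sums attached to parts of size at least two. This gives
$$\Pi=|P|^k+O\Big(\sum_{l=2}^k|P|^{k-l}(\#\mathscr P)^{-l/2}\Big),\qquad\text{hence}\qquad|P|^k\le2\Pi+O\big((\#\mathscr P)^{-k/2}\big).$$

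Each frequency of $\Pi$ arises from $O(1)$ tuples, so its coefficient is $\lesssim R^{-k}=1/Q$. Distinct frequencies are $\gtrsim1/Q$ apart, by Lemma 2.1.1. Thus $\|\Pi\|_Q\lesssim1/Q$, and (2.2.1) yields
$$\iint_{Z_{\ell_1}(y_+)\times Z_{\ell_2}(y_+)}|P(c_1u_1+c_2u_2+z)|^k\,du_1du_2\lesssim y_++y_+^2Q^{-1/2}.$$
Markov's inequality now proves (3.3.3). Since $y_+/Q\le\varrho Q^{-\gamma}\le\varrho y_+^{-\gamma}$, we deduce that
$$\mu\lesssim\varrho^{n+1}y_+^{-\gamma/2}.$$

A weighted geometric mean of this bound and (3.3.2) eliminates $\varrho$ and gives $\mu\lesssim y_+^{-\gamma\kappa/(2n+4)}$. The lemma follows from (3.1.1). ∎

### 3.4. Cancellation along one line

**Lemma 3.4.1.** *Let $\ell\in S\subset\Lambda$ have complexity at most $s\ge1$ in $S$, and put $q=2^{s-1}$. Let $E(u)$ be the product of the $E_i(\pm u)$ over $k\sigma$ slots on $\ell$, where $0<\sigma\le1/q-\kappa$. For all measurable functions $g_{\ell'}$ bounded by $1$ and all $z\in N\otimes F_v$,*
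$$Q^{-n}\int\Phi(t)\chi(\langle t,z\rangle)E(u_\ell)\prod_{\ell'\in S\setminus\{\ell\}}g_{\ell'}(u_{\ell'})\,dt\lesssim Q^{-\sigma}\big(Q^{-\sigma/2}+Q^{-\kappa}\big).$$

*Proof.* Choose $t_0,\dots,t_s\in M_{\mathbf Q}$ with $\langle t_i,e_\ell\rangle=1$, such that each line of $S\setminus\{\ell\}$ is annihilated by some $t_i$. Translate $t$ by $\sum w_it_i$ and average over $|w_i|\le Q$. The variable $t$ remains in a ball $|t|\ll Q$. After expanding $\Phi$ into characters, we are reduced to bounding, uniformly in $u$, expressions
$$\mathscr J=\mathbf E_w\,E(u+w_0+\dots+w_s)\prod_{i=0}^sf_i(w),$$
where $|f_i|\le1$ and $f_i$ does not depend on $w_i$.

Apply the Cauchy–Schwarz inequality $s-1$ times, duplicating $w_2,\dots,w_s$. This removes $f_2,\dots,f_s$. Then apply (2.2.1) in the variables $w_0,w_1$. We obtain
$$|\mathscr J|^q\ll\mathbf E\,\|\Delta\|_Q,\qquad\Delta(u)=\prod_{\epsilon\in\{0,1\}^{s-1}}\mathcal C^{|\epsilon|}E(u+w_\epsilon).$$
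Here $\mathcal C$ is complex conjugation and $w_\epsilon=\sum_{i\ge2}w_i^{(\epsilon_i)}$. Put
$$\Xi=R^{1/2}+R\max_{P,\ \epsilon\ne\epsilon'}|P(w_\epsilon-w_{\epsilon'})|,$$
the maximum being zero if $s=1$. Each difference $w_\epsilon-w_{\epsilon'}$ has density $O(1/Q)$ and is supported in a ball of radius $O(Q)$. So (3.2.4) and Hölder's inequality give $\mathbf E\,\Xi^r\lesssim R^{r/2}$ for $0\le r\le2k$.

Put $\nu=qk\sigma\le k$. The expansion of $\Delta$ is a sum over assignments of primes to $2\nu$ positions, with a common weight $\lesssim R^{-2\nu}$. Half of the positions carry the sign $+$ and half the sign $-$. Group the assignments according to the partition of the positions into classes of equal primes. Positions with the same $\epsilon$ lie in different classes, by the definition of $E_i$ and because different slots use different primes.

Call a class balanced if its signs sum to zero. Fix a partition with $2r$ positions in balanced classes. The frequency of a term depends only on the primes of the unbalanced classes, and it determines them up to $O(1)$ choices. It is a sum of $\nu-r$ logarithms minus a sum of $\nu-r$ logarithms. By Lemma 2.1.1, a ball of radius $1/Q$ contains $\lesssim1+R^{2(\nu-r)}/Q$ such frequencies.

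Now fix the unbalanced primes and sum over the others. By inclusion–exclusion we may remove the condition that the latter be distinct, at the price of merging balanced classes. The sum then factors over the classes.

- A class of size two gives $\sum_p\chi(\pm(w_\epsilon-w_{\epsilon'})\log p)+O(1)\lesssim\Xi$, with $\epsilon\neq\epsilon'$. Here we use that any two of the sets $\mathscr P_j$ are equal or disjoint.
- A larger class has size at least four and gives $\lesssim R\le\Xi^2$.

Each coefficient is therefore $\lesssim R^{-2\nu}\Xi^r$, and
$$\mathbf E\,\|\Delta\|_Q\lesssim\sum_{r=0}^\nu R^{-2\nu+r/2}\big(1+R^{2(\nu-r)}/Q\big)\ll R^{-3\nu/2}+Q^{-1}.$$
Since $R^\nu=Q^{q\sigma}$, this gives $\mathscr J\lesssim Q^{-3\sigma/2}+Q^{-1/q}$, which implies the lemma. ∎

### 3.5. Pairs of close points

We finish the proof of Proposition 3.1.3 b). Fix the set $I$ of slots where $p_i\ne p_i'$, and let $k\sigma_\ell$ be the number of its elements on $\ell$.

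Suppose first that $\sigma_\ell<\beta_0$ for all $\ell$. After cancelling the equal primes, we may apply Lemma 2.1.1 to each coordinate of $z(x)-z(x')$, with $B\lesssim Q^{C_0(\beta_0+1/k)}\le Q^{1/2}$. So $|z(x)-z(x')|\le1/Q$ forces $z(x)=z(x')$, and hence $x=x'$. These sets $I$ contribute nothing.

Otherwise, we show that the integral in (3.2.2) is $O(1)$. One of the $m$ intervals $[\beta_{j+1},\beta_j)$, for $0\le j<m$, contains no $\sigma_\ell$. The set $S=\{\ell\,;\ \sigma_\ell\ge\beta_j\}$ is non-empty, and
$$\sum_{\ell'\notin S}\sigma_{\ell'}\le\beta_j/8.$$
Choose $\ell\in S$ by Lemma 2.4.2 b). Let $\Omega'$ be the set of $t$ such that $V_{\ell'}(u_{\ell'})>Q^{1-\gamma}$ for all $\ell'\in S\setminus\{\ell\}$.

The complement of $\Omega'$ in the support of $\Phi$ lies in $\Omega$. By (3.2.1) and Lemma 3.3.1, it contributes
$$\ll\int(1+|t|)^{-n-1}dt+2^{-\varepsilon J}Q^{O(\eta)}\ll1.$$

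On $\Omega'$ we treat the factors as follows.

- The function $A$ is a superposition of characters of total mass $1$.
- For $\ell'\notin S$, the function $G_{\ell'}$ is a superposition of characters of total mass $\lesssim Q^{\sigma_{\ell'}-\theta'_{\ell'}}$.
- For $\ell'\in S\setminus\{\ell\}$, the function $G_{\ell'}\mathbf 1_{V_{\ell'}>Q^{1-\gamma}}$ is $\lesssim Q^{-(1-\gamma)\theta'_{\ell'}}$, by (3.2.3).
- The function $G_\ell$ is a constant $\lesssim Q^{\sigma_\ell-\theta_\ell'}$ times a function $E$ as in Lemma 3.4.1, with $\beta_j\le\sigma=\sigma_\ell\le\theta_\ell$.

We have $\kappa\ge\beta_j$, and both $m/k$ and $n\gamma$ are at most $\beta_j/8$. Lemma 3.4.1 thus bounds the contribution of $\Omega'$ by
$$\lesssim Q^{\,n-\sum\theta'_{\ell'}+n\gamma+\beta_j/8-\beta_j/2}\le Q^{-\beta_j/8}.$$
This is $O(1)$ when $\eta$ is small. ∎

### 3.6. The zero-one law

**Theorem 3.6.1.** *Let $X$ be a smooth projective split toric variety of dimension $n\ge2$ over a number field $F$, and let $v$ be a place of $F$. Let $H$ be a height attached to a big line bundle $L$ such that $(X,L)$ is stable. For every positive non-increasing function $\psi$, the set $\mathscr W(\psi)$ has measure zero in $X(F_v)$ if*
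$$\sum_{r\in T(F)}\psi(H(r))^n<\infty,$$
*and full measure otherwise. The series converges if and only if $\int^\infty\psi(t)^nt^{a-1}(\log t)^{b-1}dt$ does.*

*Proof.* The last assertion follows from (2.3.1), and the convergence case from the Borel–Cantelli lemma.

Assume that the series diverges, and put $\psi_h=\psi(2^{h/a})$. By (2.3.1) and monotonicity, for each fixed $j\geq1$ the series $\sum2^hh^{b-1}(\psi_{h+j}/j)^n$ diverges when $h$ runs over the multiples of $nk$. It still diverges if $j=j(h)$ tends to infinity slowly enough. Put
$$\mu_h=\min\Big(1,\ 2^hh^{b-1}\big(\psi_{h+j(h)}/j(h)\big)^n\Big),\qquad\delta_h^n=\mu_h2^{-h}h^{1-b}.$$

Discard the $h$ with $\mu_h<h^{-2}$. Sort the others into the ranges $J\le h/nk<(1+\eta)J$, where $J$ is a power of $1+\eta$. Keep only the large exponents in one residue class modulo a large integer. In this way we can arrange that successive values of $J$ have ratio at least $2kC_1$, while $\sum\mu_h$ still diverges.

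On $N\otimes F_v$, define
$$f_h(z)=\#\{x\in\mathscr F_h\,;\ |z-z(x)|\le\delta_h\}.$$
By (3.1.2), $\int f_h\asymp\mu_h$. Two balls of radii $\delta_h$ and $\delta_{h'}$ can meet only if their centres are within $1/Q=4\max(\delta_h,\delta_{h'})$. Their intersection has measure $O(\min(\delta_h,\delta_{h'})^n)$. Apply Proposition 3.1.3 b) if $h$ and $h'$ have the same $J$. Otherwise apply a) to the boxes with the larger $J$. Summing over boxes, we get
$$\int f_hf_{h'}\ll\mu_h\mu_{h'}+\mathbf 1_{h=h'}\,\mu_h.$$

By the Cauchy–Schwarz inequality, the measure of $\bigcup_{h\ge h_0}\{f_h>0\}$ is bounded below independently of $h_0$. These sets lie in a fixed bounded set. Hence $Z=\limsup\{f_h>0\}$ has positive measure, and so does $\exp Z\subset T(F_v)$.

Let $y\in\exp Z$ and $g\in T(F)$. For infinitely many $h$ there is $r\in T(F)$ with
$$H(gr)^a\asymp_g2^h,\qquad\operatorname{dist}(gy,gr)\ll_g\psi_{h+j(h)}/j(h).$$
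Since $j(h)\to\infty$, it follows that $gy\in\mathscr W(\psi)$. Thus $\mathscr W(\psi)$ contains a set of positive measure which is invariant under the dense subgroup $T(F)$ of $T(F_v)$. Such a set has full measure. ∎

In the next statement, diameters are computed with $\operatorname{dist}$.

**Corollary 3.6.2.** *Under the same hypotheses, let $0<s<n$. The $s$-dimensional Hausdorff measure of $\mathscr W(\psi)$ is zero or infinite according as $\sum_{r\in T(F)}\psi(H(r))^s$ converges or diverges. In particular, $\mathscr W(t^{-\tau})$ has dimension $a/\tau$ for $\tau\ge a/n$.*

*Proof.* In the convergence case, cover $\mathscr W(\psi)$ by the balls which define it. In the divergence case we may assume that $\psi\to0$. We use the mass transference principle [3, Theorem 3]. It applies to a locally compact metric space whose balls of radius $\delta$ have $n$-dimensional measure $\asymp\delta^n$, and to any sequence of balls with radii $\delta_i\to0$. It states that if the concentric balls of radii $\delta_i^{s/n}$ have a lim sup of full measure, then the original balls have a lim sup of infinite $s$-dimensional measure. (If $v$ is complex, we use the metric $\operatorname{dist}^{1/2}$ and double the dimensions.) Its hypothesis is Theorem 3.6.1 for $\psi^{s/n}$. ∎

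### 3.7. Necessity of stability

We now take $L=-K_X$, so that $a=1$ and $b$ is the Picard rank. Consider the following condition:

$(*)$ *There is no subspace $W$ with $0<\dim W<n$ and $n\sum_{e_\alpha\in W}D_\alpha\sim-(\dim W)K_X$.*

Since $\operatorname{Pic}(X)$ is torsion-free, $(*)$ holds whenever $K_X$ is not divisible by a prime factor of $n$.

**Theorem 3.7.1.** *Assume $(*)$. The conclusion of Theorem 3.6.1 holds for the anticanonical height if and only if $(X,-K_X)$ is stable.*

*Proof.* Suppose that there is no stable class, and take $\psi(t)^n=t^{-1}(\log t)^{-b}$ for large $t$. The series diverges. We show that $\mathscr W(\psi)$ is null. It suffices to consider approximations $r$ lying in a fixed compact subset of $T(F_v)$.

For a non-zero proper subspace $W$ spanned by rays, put
$$g_W(d)=\sum_{e_\alpha\in W}d_\alpha-\frac{\dim W}n\sum_\alpha d_\alpha.$$
By assumption, $\max_Wg_W\ge0$ on the movable cone.

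Let $\mathfrak n_\alpha$ be the product of the primes $\mathfrak p$ with $\operatorname{ord}_{\mathfrak p}r=e_\alpha$, and put $d_\alpha=\lfloor\log_2\mathrm N\mathfrak n_\alpha\rfloor$. The *remainder* of $r$ consists of its other non-zero valuations and the integer parts of the vectors $\log|r|_w$, for $w\mid\infty$. Let its contribution to (2.3.2) lie in $[2^j,2^{j+1})$, and put $h=j+\sum d_\alpha$. Then $H(r)\asymp2^h$.

We have $\varphi\ge2$ at the non-zero lattice points other than the $e_\alpha$. So the Dirichlet series counting remainders converges at $2/3$, and there are $O(2^{2j/3})$ remainders with given $j$. The product formula gives $\sum d_\alpha e_\alpha=O(1+j)$. The fan being complete, $d$ is within $O(1+j)$ of a movable class. Hence
$$\max_Wg_W(d)\ge-O(1+j).$$

Let $\mu(j,d)$ be the measure of the union of the balls attached to the points $r$ with given $j$ and $d$. Their radii are $O(\delta)$, where $\delta^n=2^{-h}h^{-b}$. The image of $r$ in the quotient of $T$ by the subtorus corresponding to $W$ is determined, up to $O(1)$ choices, by the remainder and the $\mathfrak n_\alpha$ with $e_\alpha\notin W$. Therefore
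$$\mu(j,d)\ll2^{2j/3}\,2^{\sum_{e_\alpha\notin W}d_\alpha}\,\delta^{\,n-\dim W}\ll2^{2j/3-g_W(d)}.$$
The same count with $W=0$ gives $\mu(j,d)\ll2^{-j/3}h^{-b}$.

There are $h^{O(1)}$ pairs $(j,d)$ for each $h$. For suitable constants $C$ and $C'$, the pairs with $j>C\log h$ have finite total measure by the second bound. So do the remaining pairs with $g_W(d)>C'\log h$ for some $W$, by the first bound. Every other pair satisfies, for some $W$,
$$\sum d_\alpha e_\alpha=O(\log h),\qquad\sum d_\alpha=h+O(\log h),\qquad g_W(d)=O(\log h).$$

By $(*)$, the form $g_W$ does not vanish identically on the $b$-dimensional space of curve classes. These conditions therefore have $O(h^{b-2}(\log h)^{O(1)})$ solutions. They contribute $O(h^{-2}(\log h)^{O(1)})$, which is summable. The Borel–Cantelli lemma concludes the proof. ∎

**Corollary 3.7.2.** *On a smooth projective split toric surface, the conclusion of Theorem 3.6.1 holds for the anticanonical height if and only if the surface is an iterated blow-up of $\mathbf P^2$.*

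*Proof.* Suppose that $(*)$ fails for a line $W$. Then some element of $M$ takes the value $1$ on the ray generators in $W$, and $-1$ on the others. So $W$ contains exactly one generator. In a suitable basis it is $(0,1)$, and the others have the form $(x,-1)$. By smoothness, the neighbours of $(0,1)$ are $(\pm1,-1)$, and consecutive values of $x$ differ by $1$. Thus $(0,-1)\in W$ is also a generator, a contradiction. Hence $(*)$ holds.

On a surface, the movable classes are the nef classes, and stability is an open condition. So $(X,-K_X)$ is stable if and only if the tangent bundle is stable for some polarization. By Hering, Nill and Süß [11, Theorem 1.1], this happens exactly for the iterated blow-ups of $\mathbf P^2$. ∎

**Remark 3.7.3.** For unstable pairs we do not determine the series which replaces that of Theorem 3.6.1; for $\mathbf P^1\times\mathbf P^1$ it is given in [6]. Non-split tori are not covered either. The proof uses that each boundary divisor contributes a sum in a single variable of $F_v$.
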